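# Even cycles and theta graphs at the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that
$$\operatorname{ex}(n,C_{2\ell})\le\Big(\tfrac12(\ell-1)^{\frac{\ell-1}{2\ell}}+o(1)\Big)n^{1+1/\ell}.$$
This improves the best known bound for every $\ell\ge4$, and its bipartite version is asymptotically sharp for $C_{10}$. For the theta graph with $t$ paths of even length $\ell\ge4$, we reduce the factor $t^{1-1/\ell}$ in the bound of Bukh and Tait to $t^{1/2}$. This is the correct order whenever $\log n\le t\le n^{c}$. We prove the corresponding result for Berge theta hypergraphs with paths of any length $\ell\ge3$. It shows that the dependence on $t$ conjectured by Xu, Zhang and Ge is correct for $\ell=3$ and incorrect for every $\ell\ge4$.

## 1. Introduction

The theta graph $\Theta_{\ell,t}$ consists of $t$ internally disjoint paths of length $\ell$ with the same two ends. Thus $\Theta_{\ell,2}=C_{2\ell}$. We write $z(n_1,n_2,F)$ for the maximum number of edges in an $F$-free bipartite graph with parts of sizes $n_1,n_2$.

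### Even cycles

Bondy and Simonovits [4] proved that $\operatorname{ex}(n,C_{2\ell})\le(c_\ell+o(1))n^{1+1/\ell}$ with $c_\ell=O(\ell)$. The coefficient was reduced to

- $8(\ell-1)$ by Verstraëte [17],
- $\ell-1$ by Pikhurko [16],
- $80\sqrt\ell\log\ell$ by Bukh and Jiang [5],
- $16\sqrt{5\ell\log\ell}$ by He [12].

For $\ell=3$, Füredi, Naor and Verstraëte [9] obtained the coefficient $0.6272$ and a sharp bipartite bound. For odd $\ell$, Naor and Verstraëte [15] proved $z(n_1,n_2,C_{2\ell})\le(2\ell-3)\big((n_1n_2)^{(\ell+1)/2\ell}+n_1+n_2\big)$. He [12] identified the order $\sqrt\ell$ as the limit of breadth-first search arguments. We reach this order, with a coefficient below $\frac12\sqrt\ell$.

**Theorem 1.** *Fix $\ell\ge3$ and let $n\to\infty$.*

*(a) We have* $\operatorname{ex}(n,C_{2\ell})\le\big(\tfrac12(\ell-1)^{\frac{\ell-1}{2\ell}}+o(1)\big)n^{1+1/\ell}$.

*(b) If $\ell$ is odd and $n_1+n_2=n$, then*
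$$z(n_1,n_2,C_{2\ell})\le(\ell-1)^{\frac{\ell-1}{2\ell}}(n_1n_2)^{\frac{\ell+1}{2\ell}}+o(n^{1+1/\ell}).$$

*(c) If $\ell$ is even and $s$ is fixed, then* $\operatorname{ex}(n,\{K_{2,s},C_{2\ell}\})\le(\tfrac12+o(1))n^{1+1/\ell}$.

The coefficient in (a) drops from $3$ to $0.755$ for $C_8$, and from $4$ to $0.871$ for $C_{10}$. For $\ell=3$, parts (a) and (b) already follow from [9]. Part (c) says that for even $\ell$, forbidding only $C_4$ and $C_{2\ell}$ already forces the Moore bound for girth greater than $2\ell$.

Compare (b) with a construction of Lazebnik, Ustimenko and Woldar [14]. Take a bipartite graph of girth greater than $2\ell$, and replace each vertex on one side by $\ell-1$ copies. The result is $C_{2\ell}$-free. Indeed, a $2\ell$-cycle would project onto a tree in which every uncopied vertex is a leaf. That tree is a star, so the cycle would need $\ell$ copies of its centre.

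Apply this to Benson's $(q+1)$-regular graphs of girth $12$, which have $(1+o(1))q^5$ vertices on each side [3]. Together with (b) and the density of primes, this gives an asymptotic formula.

**Corollary 2.** $z(n,4n,C_{10})=(4+o(1))n^{6/5}$.

More generally, let $\ell$ be odd, and suppose that the bipartite Moore bound $(n_1n_2)^{(\ell+1)/2\ell}$ is asymptotically attained when $n_2=(\ell-1)n_1$. Then the same construction attains (b), and attains (a) up to a factor $2^{1/\ell}$. So one cannot lower the $\frac12$ in $\frac12\sqrt\ell$ for large $\ell$ without improving the Moore bound.

### Theta graphs

Faudree and Simonovits [8] proved $\operatorname{ex}(n,\Theta_{\ell,t})=O_{\ell,t}(n^{1+1/\ell})$. Bukh and Tait [6] proved
$$\operatorname{ex}(n,\Theta_{\ell,t})=O_\ell(t^{1-1/\ell}n^{1+1/\ell})\tag{1}$$
and showed that this is sharp for odd $\ell$ and large $t$. For even $\ell$ their lower bound is $\Omega_\ell(t^{1/\ell}n^{1+1/\ell})$, and they asked to close the gap.

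**Theorem 3.** *For every even $\ell\ge4$ there is $A$ such that, for all $t\ge2$ and $n\ge t^A$,*
$$\operatorname{ex}(n,\Theta_{\ell,t})\le25\sqrt{\ell t}\;n^{1+1/\ell}.$$
*If also $t\ge\log n$, then $\operatorname{ex}(n,\Theta_{\ell,t})=\Omega_\ell(\sqrt t\,n^{1+1/\ell})$.*

A hypergraph contains a *Berge copy* of a graph $F$ if the edges of some copy of $F$ on its vertex set lie in distinct hyperedges. Let $\operatorname{ex}_r(n,\Theta^B_{\ell,t})$ be the maximum size of an $n$-vertex $r$-uniform hypergraph with no Berge copy of $\Theta_{\ell,t}$.

Gerbner, Methuku and Palmer [10] proved the upper bound $O_{\ell,r}(t^{r-1-1/\ell}n^{1+1/\ell})$. Xu, Zhang and Ge [18] proved the lower bound $\Omega_{\ell,r}(t^{1/\ell}n^{1+1/\ell})$ and conjectured that the upper bound is tight for large $t$. Throughout the paper, put
$$\beta=\lceil\ell/2\rceil/\ell .$$

**Theorem 4.** *For all $\ell,r\ge3$ there is $A$ such that, for $t\ge2$ and $n\ge t^A$,*
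$$\operatorname{ex}_r(n,\Theta^B_{\ell,t})=O_{\ell,r}(t^{r-2+\beta}n^{1+1/\ell}).$$
*This is sharp up to the implied constant if $t\ge\log n$. For $\ell=3$ it is sharp for every $t\ge6r$.*

We have $\beta=1-1/\ell$ for $\ell=3$ and $\beta<1-1/\ell$ for $\ell\ge4$. So Theorem 4 decides the conjecture for all $\ell,r\ge3$.

For $\ell\ge4$ and fixed $t$, the upper bounds in Theorems 3 and 4 hold, but we do not prove matching lower bounds. We also give no explicit value of $A$ or of the $o(1)$ terms.

### Method

Call two vertices twins if they have very many common neighbours. Our main structural result, Proposition 8, says that two typical short paths with the same ends can separate only by stepping to twins. There is one exceptional configuration, which turns out to be harmless.

Section 2 shows that almost every edge can be varied by twins at only one of its ends. This is the source of the square root. Section 3 deduces the upper bounds from Proposition 8, Section 4 proves that proposition, and Section 5 gives the constructions.

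## 2. Twins

Fix $\ell\ge3$. In Sections 2–4, $G$ runs through a sequence of $n$-vertex $\Theta_{\ell,t}$-free graphs with $n\to\infty$ and $2\le t=n^{o(1)}$. We apply the results to a putative sequence of counterexamples, so we may pass to subsequences. Put $d=n^{1/\ell}$. We treat three cases together.

- **(E)** $\ell$ is even, and $G_0=G$.
- **(C)** $\ell$ is odd, $t=2$, and $G_0=G$.
- **(T)** $\ell$ is odd, and $G_0$ consists of the edges of $G$ that lie in triangles. For each such edge fix the third vertex of one triangle, called its *apex*.

For $p\ne q$, let $S(p,q)$ be the set of interior vertices of a maximal family of internally disjoint $p$–$q$ paths of length $\ell$ in $G$. Then $|S(p,q)|<\ell t$, and every $p$–$q$ path of length $\ell$ has an interior vertex in $S(p,q)$.

**Lemma 5.** *Deleting $o(nd)$ edges from $G_0$ leaves a graph $H$ of maximum degree at most $d^{1+o(1)}$.*

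*Proof.* By (1), any $N$ vertices of $G$ span at most $\kappa N^{1+1/\ell}$ edges, where $1\le\kappa=t^{O(1)}$. Put $K=(\kappa\log n)^\ell=n^{o(1)}$, and let $U$ consist of the $\lceil n/K\rceil$ vertices of largest degree in $G$.

Split the other vertices into at most $\lceil K\rceil$ sets of size at most $|U|$. This shows that the number of edges meeting $U$ is at most
$$\lceil K\rceil\kappa(2|U|)^{1+1/\ell}=O(nd/\log n).$$
Delete these edges. Every vertex outside $U$ has degree at most $2e(G)/|U|\le2\kappa Kd$. ∎

**Lemma 6.** *For every vertex $x$, the graph $G[N_G(x)]$ is $\ell t$-degenerate. If $Y\subseteq N_G(x)$ and $x\notin U$, then at most $4\ell t(|U|+|Y|)$ pairs in $U\times Y$ are adjacent.*

*Proof.* A graph of minimum degree at least $\ell t$ contains a spider with $t$ legs of length $\ell-1$, centred at any prescribed vertex. If the spider avoids $x$ and its leaves lie in $N_G(x)$, we obtain $\Theta_{\ell,t}$. This proves the first claim.

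Suppose the second claim fails. Assign each vertex of $U\cap Y$ at random to just one of $U,Y$. Some outcome gives a bipartite graph with more than $\ell t(|U|+|Y|)$ edges, and hence a subgraph of minimum degree at least $\ell t$. Choose the side of the spider's centre so that its leaves lie in $Y$. ∎

Put $\eta=1/(2\ell)$. Two distinct vertices are *twins* if they have at least $d^{1-\eta}$ common neighbours in $H$. For an edge $uv$ of $H$, define
$$\mu(u,v)=\big|\{v'\in N_H(u):v'=v\text{ or }v'\text{ is a twin of }v\}\big|.$$
Let $\lambda=\ell-1$ if $t=2$, and let $\lambda=9\ell t$ otherwise.

**Lemma 7.** *Deleting $o(nd)$ edges from $H$ leaves a graph $H'$ with an orientation such that every edge $u\to v$ satisfies $\mu(u,v)\le\lambda$ and $\mu(v,u)=1$.*

*Proof.* Let $L$ be the maximum number of twins of a vertex. Lemma 6 gives $Ld^{1-\eta}\le4\ell t(L+d^{1+o(1)})$, so $L\le d^{\eta+o(1)}$.

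First delete the edges $xy$ with $\mu(y,x)>\lambda$. If $t=2$, such a $y$ is adjacent to $x$ and to $\ell-1$ twins of $x$. Since $G$ is $K_{\ell,\ell}$-free, there are at most $\ell nL^{\ell-1}=o(nd)$ such edges. If $t>2$, fix $x$ and let $Y$ be the set of such $y$. Lemma 6 gives $8\ell t|Y|\le4\ell t(L+|Y|)$, so $|Y|\le L$. Again we delete $o(nd)$ edges.

It remains to show that only $o(nd)$ edges $xy$ have both $\mu(x,y)>1$ and $\mu(y,x)>1$. We then delete these as well, and the orientation exists.

Name the ends of each such edge $x,y$ in some order. In case (T), do this so that for all $x$ and $w$, at most $\ell t$ of the edges with first end $x$ have apex $w$. This is possible because $G[N_G(w)]$ is $\ell t$-degenerate.

For each such edge choose a twin $x'$ of $x$ adjacent to $y$, and a twin $y'$ of $y$ adjacent to $x$. At most $nL^2=o(nd)$ edges have $x'=y'$. For every other edge, the four vertices are distinct, and we join $(x,x')$ on the left to $(y,y')$ on the right in an auxiliary bipartite graph $\Gamma$. Each side of $\Gamma$ is a copy of the set of ordered twin pairs.

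Since $2nL\sqrt d=o(nd)$, we may suppose for a contradiction that $e(\Gamma)>2nL\sqrt d$. Pass to a subgraph of minimum degree at least $\sqrt d$. Each vertex of $G$ lies in at most $2L$ ordered twin pairs, and $tL=o(\sqrt d)$. So any tree on at most $\ell t$ vertices embeds greedily in this subgraph, with its root on a prescribed side, using pairwise disjoint pairs.

Through the edges $xy'$ and $x'y$, a path in this tree yields two disjoint paths of the same length in $G$ between its end pairs. We now obtain a contradiction in each case.

- In case (C), embed a path of length $\ell-2$ and close each end with a new common neighbour. This gives $C_{2\ell}$.
- In case (E), embed a spider with $t$ legs of length $\ell/2-1$ and close each leg with a new common neighbour. This gives $\Theta_{\ell,t}$ between the two vertices of the central pair.
- In case (T), embed a spider with $t$ legs of length $(\ell-3)/2$, possibly zero, all ending on the left. An end pair $(x,x')$ has at least $\sqrt d$ walks $x,w,y,x'$, where $w$ is the apex of $xy$. Any given vertex occurs as $w$ or $y$ in at most $\ell t+1$ of them. So we can close the legs with such walks, always using new vertices $w,y$. This gives $\Theta_{\ell,t}$. ∎

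## 3. The upper bounds

Two paths $x_0\dots x_\ell$ and $y_0\dots y_\ell$ are *parallel* if, whenever $x_i=y_i$ and $|j-i|=1$, the vertices $x_j,y_j$ are equal or twins.

**Proposition 8.** *After passing to a subsequence, all but $o(n^2)$ walks of length $\ell$ in $H$ can be declared* good, *so that good walks are paths and the following holds. If good walks $P,Q$ from $u$ to $v$ share an interior vertex, then either*

1. *$P$ and $Q$ are parallel; or*
2. *we are in case (C), $\ell\ge5$, and $P,Q$ are the only good walks from $u$ to $v$.*

We assume this for now. For a walk $P$ of length $\ell$ in $H'$, let $f(P)$ be the number of its first $\ell-1$ steps that follow the orientation. Every family $\mathcal P$ of pairwise parallel $u$–$v$ paths in $H'$ satisfies
$$\sum_{P\in\mathcal P}\lambda^{-f(P)}\le1.\tag{2}$$
To see this, generate a member of $\mathcal P$ from $u$, choosing each next vertex uniformly among those that extend the current prefix within $\mathcal P$. Along $P=x_0\dots x_\ell$ there are at most $\mu(x_i,x_{i+1})$ choices at $x_i$, and the last step is forced. So $P$ has probability at least $\lambda^{-f(P)}$.

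Write $M=e(H')=e(G_0)-o(nd)$. We may assume $M>0$.

**Proof of Theorem 1.** Here $t=2$, and we are in case (E) or (C). Any two good walks with the same ends share an interior vertex, since $G$ is $C_{2\ell}$-free.

Let $g(P)$ be the average of $f$ on $P$ and on its reverse. Then
$$2g(P)=\ell-2+\mathbf 1[\text{first step is forward}]+\mathbf 1[\text{last step is backward}].$$
For all $u,v$, the sum of $\lambda^{-g(P)}$ over good $u$–$v$ walks in $H'$ is at most $1$. If these walks are pairwise parallel, this follows from (2) in both directions and the AM–GM inequality. In the exceptional case the sum is at most $2(\ell-1)^{-(\ell-2)/2}\le1$. Summing over all walks of length $\ell$ in $H'$ therefore gives
$$\sum_P\lambda^{-g(P)}\le(1+o(1))n^2.\tag{3}$$

We bound the sum below by an entropy argument, as in [1]. Let $W$ be a simple random walk of length $\ell$ whose first step is a uniformly random ordered adjacent pair. All its steps have this distribution, so $\mathbb E\,g(W)=(\ell-1)/2$. By convexity its entropy satisfies
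$$\mathbb H(W)=\log2M+(\ell-1)\sum_v\frac{\deg v}{2M}\log\deg v\ \ge\ \log\frac{(2M)^\ell}{n^{\ell-1}}.$$
Jensen's inequality gives $\log\sum_P\lambda^{-g(P)}\ge\mathbb H(W)-\mathbb E\,g(W)\log\lambda$. With (3), we obtain
$$(2M)^\ell\le(1+o(1))\lambda^{(\ell-1)/2}n^{\ell+1}.$$
This proves (a). In (c) there are no twins for large $n$, and the exceptional case does not occur. So the same argument works with $\lambda=1$.

For (b), count only walks starting in the first part. The right side of (3) becomes $n_1n_2+o(n^2)$. Start $W$ with a uniformly random edge, traversed from the first part to the second. Since $\ell$ is odd, its first and last steps again have the same distribution. Its entropy is at least $\log\big(M^\ell/(n_1n_2)^{(\ell-1)/2}\big)$. Hence
$$M^\ell\le\lambda^{(\ell-1)/2}(n_1n_2)^{(\ell+1)/2}+o(n^{\ell+1}),$$
which proves (b). ∎

**Proof of the upper bounds in Theorems 3 and 4.** Consider case (E) or (T). A random partition shows that there are disjoint sets $X,Y$ with at least $M/4$ edges directed from $Y$ to $X$. Keep only these edges, and repeatedly delete vertices of degree less than $M/(8n)$. At least $M/8$ edges remain.

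There are now at least $n(M/8n)^\ell$ walks of length $\ell$ starting in $X$, and each has $f(P)=\lceil\ell/2\rceil-1$. Good $u$–$v$ walks through a given vertex of $S(u,v)$ are pairwise parallel. So (2) gives
$$n(M/8n)^\ell\le\ell t\,\lambda^{\lceil\ell/2\rceil-1}n^2+o(n^2).$$
Thus $e(G_0)\le(8+o(1))(9\ell t)^\beta n^{1+1/\ell}$.

It follows that for some $A$, every $\Theta_{\ell,t}$-free graph on $n\ge t^A$ vertices satisfies
$$e(G_0)\le\tfrac{25}{3}(9\ell t)^\beta n^{1+1/\ell}.\tag{4}$$
Otherwise, counterexamples for $A=1,2,\dots$ would form a sequence with $n\to\infty$ and $t=n^{o(1)}$. For even $\ell$, (4) is the upper bound in Theorem 3.

For $r\ge3$, every copy of $K_r$ in $G$ lies in $G_0$. Neighbourhoods are $\ell t$-degenerate, so a vertex $v$ lies in at most $(\ell t)^{r-2}\deg_{G_0}(v)$ copies. By (4), $G$ has $O_{\ell,r}(t^{r-2+\beta}n^{1+1/\ell})$ copies of $K_r$.

Let $\operatorname{ex}(n,K_r,F)$ denote the maximum number of copies of $K_r$ in an $n$-vertex $F$-free graph. Gerbner and Palmer [11] proved
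$$\operatorname{ex}(n,K_r,F)\le\operatorname{ex}_r(n,F^B)\le\operatorname{ex}(n,K_r,F)+\operatorname{ex}(n,F).\tag{5}$$
Together with (1), this gives the upper bound in Theorem 4. ∎

## 4. Proof of Proposition 8

### 4.1 Dimension

We use Hrushovski's coarse pseudofinite dimension [13]; see [2, §2.1] for a self-contained account. Informally, $\delta(a/b)=\alpha$ means that a tuple like $a$ can be chosen in $d^{\alpha+o(1)}$ ways once $b$ is known.

Regard each $G$ as a finite structure with relations for $E(G)$, $E(H)$, twins, apexes, and "$z\in S(p,q)$". Take an ultraproduct along a nonprincipal ultrafilter, and keep the names $G,H$ for the resulting graphs.

For a definable set $U$, let $\delta(U)$ be the ultralimit of $\log|U|/\log d$. For finite tuples of vertices $a,b$, put
$$\delta(a/b)=\inf\{\delta(U):a\in U,\ U\text{ is definable with parameters }b\}.$$
Write $\delta(a)$ when $b$ is empty. The *type* of a tuple is the set of parameter-free formulas that it satisfies. After adding countably many relations to the language, the following standard facts hold.

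- **Chain rule.** The number $\delta(a/b)\ge0$ depends only on the type of $(a,b)$. We have $\delta(a/bc)\le\delta(a/b)$ and $\delta(ab/c)=\delta(a/bc)+\delta(b/c)$.
- **Fresh copies.** If $b'$ has the same type as $b$, then for any $a,c$ there is $a'$ such that $(a',b')$ has the same type as $(a,b)$ and $\delta(a'/b'c)=\delta(a/b)$.
- **Compactness.** A definable set covered by countably many definable sets is covered by finitely many of them.

Put $\operatorname{cl}(a)=\{v:\delta(v/a)=0\}$. If all entries of $b$ lie in $\operatorname{cl}(a)$, the chain rule gives $\delta(c/ab)=\delta(c/a)$ for every $c$. In particular, $\operatorname{cl}(b)\subseteq\operatorname{cl}(a)$.

When we take a fresh copy, $c$ always lists all vertices chosen so far. By the chain rule, an entry of $a$ outside $\operatorname{cl}(b)$ is copied to a vertex outside $\operatorname{cl}(b'c)$. In particular, it is copied to a new vertex.

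### 4.2 Free paths and generic walks

A path $z_0\dots z_m$ in $G$, with $m\ge2$ and ends $p=z_0$, $q=z_m$, is *free* if no interior vertex lies in $\operatorname{cl}(p,q)$. Since $t=n^{o(1)}$, we have $S(p,q)\subseteq\operatorname{cl}(p,q)$. Hence
$$\text{there is no free path of length }\ell.\tag{6}$$

Call $s\in\{1,\dots,m-1\}$ *admissible* for a free path if none of $z_{m-s+1},\dots,z_m$ lies in $\operatorname{cl}(p,z_{m-s})$. The case $s=1$ of the next lemma is a form of the zigzag argument used in [8, 6].

**Lemma 9.** *Let $z_0\dots z_m$ be a free path with ends $p,q$, where $m\le\ell$.*

*(i) If $s$ is admissible, there is a free path of length $m+is$ for every $i\ge0$.*

*(ii) We have $q\in\operatorname{cl}(p,z_{m-1})$.*

*(iii) If $m\ge3$ and $m\equiv\ell\pmod2$, then $q\in\operatorname{cl}(p,z_{m-2})$.*

*Proof.* Say that $v$ is *at level $j$* if $(p,v)$ has the type of $(p,z_j)$. From the current vertex $v$, fresh copies over $(p,v)$ allow three moves.

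- *Down:* from level $m$, follow a copy of $z_{m-1},\dots,z_{m-s}$.
- *Up:* from level $m-s$, follow a copy of $z_{m-s+1},\dots,z_m$.
- *Home:* from level $m$, follow a copy of $z_{m-1},\dots,z_1$, and then step to $p$.

By freeness and admissibility, every vertex created in a move lies outside the closure of the vertices chosen before that move.

Start at $q$ if $i$ is even, and at $z_{m-s}$ if $i$ is odd. Make $i$ alternating down and up moves, ending at level $m$, and then go home. The result is a free path of length $m+is$, proving (i).

If (ii) fails, then $1$ is admissible, and (i) contradicts (6). If (iii) fails, then (ii) shows that also $z_{m-1}\notin\operatorname{cl}(p,z_{m-2})$. So $2$ is admissible, and (i) again contradicts (6). ∎

Put $D(x,y)=\delta(y/x)$. This satisfies the triangle inequality, and $D(x,y)=D(y,x)$ whenever $\delta(x)=\delta(y)$. We always have $\delta(x)\le\ell$, and $D(x,y)\le1$ for every edge $xy$ of $H$.

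A walk $x_0\dots x_j$ in $H$ therefore has $\delta(x_0\dots x_j)\le\ell+j$. Call it *generic* if equality holds. Subwalks and reverses of generic walks are generic. On a generic walk, $\delta(x_i)=\ell$ and $\delta(x_{i+1}/x_0\dots x_i)=1$. In particular, it is a path.

**Lemma 10.** *A generic walk $x_0\dots x_j$ with $j\le\ell$ lies in $\operatorname{cl}(x_0,x_j)$. Consequently, $D(x_0,x_j)=j$.*

*Proof.* Use induction on $j$; the cases $j\le1$ are trivial. For $j\ge2$, Lemma 9(ii) shows that the path is not free. So some interior $x_i$ lies in $\operatorname{cl}(x_0,x_j)$. Apply the induction hypothesis on both sides of $x_i$. ∎

The link with twins is the following observation:
$$\text{if }ux,\ uy\text{ are generic edges and }D(x,y)=0,\text{ then }x,y\text{ are equal or twins.}\tag{7}$$
Indeed, $\delta(u/xy)=\delta(u/x)=1$, whereas the common $H$-neighbourhood of distinct non-twins has dimension at most $1-\eta$.

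### 4.3 Detours

For $2\le b<\ell$, a *$b$-detour* is a walk $z_0\dots z_{b+1}$ such that $z_0\dots z_b$ and $z_1\dots z_{b+1}$ are generic and $D(z_0,z_{b+1})=b-1$. The reverse of a detour is a detour.

**Lemma 11.** *Let $y_0\dots y_j$ be generic, with $1\le j<\ell$. Let $x$ be an $H$-neighbour of $y_0$ with $D(x,y_j)\le j-1$. Then either $D(x,y_1)=0$, or $xy_0\dots y_b$ is a $b$-detour for some $2\le b\le j$.*

*Proof.* We have
$$\ell+j=\delta(y_0y_j)\le\delta(x)+D(x,y_j)+\delta(y_0/xy_j).$$
This forces $\delta(x)=\ell$ and $\delta(y_0/xy_j)=1$.

Let $b\ge1$ be least with $y_b\in\operatorname{cl}(x,y_j)$. Then $\delta(y_0/xy_b)=1$, and none of $y_0,\dots,y_{b-1}$ lies in $\operatorname{cl}(x,y_b)$. If $x=y_b$, then $b=D(y_0,y_b)\le1$, and we are done.

Otherwise $xy_0\dots y_b$ is a free path of length at most $\ell$. Lemma 9(ii) gives $y_b\in\operatorname{cl}(x,y_{b-1})$, so
$$\ell+b\le\delta(xy_0\dots y_b)=\delta(xy_0\dots y_{b-1})\le\ell+b.$$
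Thus $xy_0\dots y_{b-1}$ is generic. Moreover, $\delta(xy_b)=\delta(xy_0y_b)-1=\ell+b-1$, so $D(x,y_b)=b-1$. This is the first alternative if $b=1$, and the second if $b\ge2$. ∎

**Lemma 12.** *Let $Z=z_0\dots z_{b+1}$ be a $b$-detour with ends $p,q$. Then $Z$ is a free path, $\delta(Z)=\ell+b$, $\delta(Z/pq)=1$, and $Z\subseteq\operatorname{cl}(z_1,q)$. Every $s$ with $2\le s\le b$ is admissible. In particular, $b\equiv\ell\pmod2$ and $b\le\ell-2$.*

*Proof.* The walk is a path, because its two generic subwalks are paths and $D(p,q)>0$. By Lemma 10,
$$Z\subseteq\operatorname{cl}(p,z_i,q)\qquad(1\le i\le b).\tag{8}$$
Taking $i=1$ gives $\delta(Z)\le\delta(pq)+1=\ell+b$. Since $\delta(z_1q)=\ell+b$, equality holds and $Z\subseteq\operatorname{cl}(z_1,q)$. By (8), $\delta(z_i/pq)=\delta(Z/pq)=1$ for every interior vertex, so $Z$ is free.

Let $1\le i\le b-1$. Then $\delta(pz_i)=\ell+i<\delta(Z)$, so (8) shows that $q\notin\operatorname{cl}(p,z_i)$. By genericity, $z_{i+1},\dots,z_b$ also lie outside $\operatorname{cl}(p,z_i)$. Hence $s=b+1-i$ is admissible.

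Finally, Lemma 9(i) with $s=2$ and (6) show that $b+1\not\equiv\ell\pmod2$. ∎

**Lemma 13.** *There are no detours in cases (E) and (T). In case (C), every $b$-detour has $b=\ell-2$.*

*Proof. Case (E).* Take a $b$-detour with $b$ minimal. By Lemma 12, $b$ is even and $b+1<\ell$. Join the detour to a fresh copy of itself over its ends. This gives a cycle $C=(c_i)$, indexed modulo $2b+2$, with $\delta(C)=\ell+b+1$.

Call $i$ *special* if both $c_i\dots c_{i+b+1}$ and $c_{i+b+1}\dots c_{i+2b+2}$ are $b$-detours. Index the cycle so that $0$ is special.

Apply the containment in Lemma 12 to the first half and then to the second. This gives $C\subseteq\operatorname{cl}(c_1,c_{b+1},c_{b+2})$. So the walk $c_1\dots c_{b+2}$, of length $b+1$, is generic, and
$$D(c_1,c_{b+2})=b+1.\tag{9}$$

Apply Lemma 11 to its reverse, with $x=c_{b+3}$. The other arc of the cycle shows that $D(c_{b+3},c_1)\le b$. Also $D(c_{b+3},c_{b+1})=2$, so the first alternative is excluded. We obtain a $b'$-detour beginning $c_{b+3},c_{b+2},\dots$, with $b'\le b+1$. By parity and minimality, $b'=b$.

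Thus $c_2\dots c_{b+3}$ is a $b$-detour. Shifting the argument by $b+1$ shows that the complementary arc is one too. So $2$ is special.

Repeating the argument shows that every even index is special. In particular $b+2$ is special, so $D(c_{b+2},c_1)=b-1$. This contradicts (9).

*Case (T).* Let $Z=z_0\dots z_{b+1}$ be a $b$-detour with ends $p,q$. Then $b$ is odd, $3\le b\le\ell-2$, and $q\notin\operatorname{cl}(p,z_{b-1})$.

Let $w$ be the apex of $z_1z_2$. Then $w\in\operatorname{cl}(z_1,z_2)\subseteq\operatorname{cl}(p,z_{b-1})$. By genericity, no vertex of $Z$ other than $z_1,z_2$ lies in $\operatorname{cl}(z_1,z_2)$. So $w\notin Z$.

If $w\notin\operatorname{cl}(p,q)$, then $p,z_1,w,z_2,\dots,z_b,q$ is a free path of length $b+2$. If $w\in\operatorname{cl}(p,q)$, then $w,z_2,\dots,z_b,q$ is a free path of length $b$. In either case Lemma 9(iii) gives
$$q\in\operatorname{cl}(p,w,z_{b-1})=\operatorname{cl}(p,z_{b-1}),$$
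a contradiction.

*Case (C).* Let $Z$ be a $b$-detour with ends $p,q$ and $b\ne\ell-2$. Then $b\ge3$ and $\ell-(b+1)=3+2i$ for some $i\ge0$. Both $2$ and $3$ are admissible.

Starting at $q$, use the moves from Lemma 9. Go down and up once with $s=3$, go down and up $i$ times with $s=2$, and then go home. All vertices created are new. Together with $Z$, this gives a cycle of length $2(b+1)+6+4i=2\ell$, a contradiction. ∎

**Lemma 14.** *Let $x_0\dots x_j$ and $y_0\dots y_j$ be generic, with $1\le j<\ell$, $x_0=y_0$ and $D(x_j,y_j)=0$. Suppose that $D(x_1,y_1)>0$. Then we are in case (C), $\ell\ge5$, $j=\ell-1$, and $x_1y_0\dots y_{\ell-2}$ is a detour.*

*Proof.* Apply Lemma 11 with $x=x_1$, and then Lemma 13. This gives everything except that $j$ might equal $b:=\ell-2$. Suppose it does. Then
$$D(x_2,y_{b-1})\le D(x_2,x_b)+D(x_b,y_b)+D(y_b,y_{b-1})\le b-1.$$
Apply Lemma 11 to the generic walk $x_1y_0\dots y_{b-1}$ and the neighbour $x_2$ of $x_1$. Since $D(x_2,y_0)=2$, Lemma 13 shows that $x_2x_1y_0\dots y_{b-1}$ is a detour.

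We now have free paths of length $\ell-1$ from $x_1$ to $y_b$ and from $x_2$ to $y_{b-1}$. Their four ends are distinct: $x_2\ne y_b$ because $D(x_0,x_2)=2<b$, and every other pair lies on one of the two paths. Fresh copies of these paths over their ends, together with the edges $x_1x_2$ and $y_{b-1}y_b$, form a $C_{2\ell}$. This is a contradiction. ∎

### 4.4 Completing the proof

We first prove the dichotomy of Proposition 8 in the ultraproduct, with "generic" in place of "good".

Let $P=x_0\dots x_\ell$ and $Q=y_0\dots y_\ell$ be generic walks from $u$ to $v$. By Lemma 10, a vertex $x$ on a generic walk from $u$ has position $D(u,x)$. So two such walks can meet only at equal positions.

Suppose that $P,Q$ share an interior vertex and are not parallel. By (7), after reversing both if necessary, there is $i$ with $x_i=y_i$ and $D(x_{i+1},y_{i+1})>0$. Let $j>i$ be the next position at which they meet. Then $j-i<\ell$. Lemma 14 shows that we are in case (C), that $\ell\ge5$, and that $j-i=\ell-1$.

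Lemma 14 also gives $D(x_{j-1},y_{j-1})>0$, since otherwise it would apply to segments of length $\ell-2$. The situation is therefore symmetric under reversal, and we may assume $(i,j)=(0,\ell-1)$. The initial segments of $P,Q$ form a cycle $C$ of length $2\ell-2$.

Let $R=z_0\dots z_\ell$ be any generic walk from $u$ to $v$. As $G$ is $C_{2\ell}$-free, $R$ shares an interior vertex with each of $P,Q$. If it meets $P$ at one of the positions $1,\dots,\ell-2$, then $D(z_1,x_1)=0$ by Lemma 14. The same holds for $Q$, and these cannot both happen because $D(x_1,y_1)>0$. By symmetry, assume that $R$ avoids $y_1,\dots,y_{\ell-2}$. Then $z_{\ell-1}=y_{\ell-1}=x_{\ell-1}$.

Suppose that $R\ne P$, and let $k$ be least with $z_k\ne x_k$. Then $1\le k\le\ell-2$ and $z_k\notin C$. There are two cases.

- If $z_k,x_k$ are twins, take a new common neighbour $w$. Replacing the edge $x_{k-1}x_k$ of $C$ by $x_{k-1},z_k,w,x_k$ gives a $C_{2\ell}$.
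- Otherwise $D(x_k,z_k)>0$ by (7). Apply Lemma 14 to the segments of $P,R$ between positions $k-1$ and $\ell-1$. It gives $k=1$ and a detour from $x_1$ to $z_{\ell-2}$. There is also a detour from $x_1$ to $y_{\ell-2}$. Fresh copies of these two detours, together with the path $z_{\ell-2},y_{\ell-1},y_{\ell-2}$, form a $C_{2\ell}$.

Both cases are impossible. So $P,Q$ are the only generic walks from $u$ to $v$, as required.

It remains to return to the finite graphs. List the parameter-free definable sets of $(\ell+1)$-tuples of dimension less than $2\ell$ as $B_1,B_2,\dots$. A walk of length $\ell$ in $H$ is generic exactly when it lies in none of them.

A failure of the conclusion of Proposition 8 is witnessed by a triple of walks $(P,Q,R)$, and the set of such triples is definable. We have shown that every such triple has a member in some $B_i$. By compactness, finitely many of the $B_i$ suffice. Their union $B$ has dimension less than $2\ell$.

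By Łoś's theorem, there are $\varepsilon>0$ and infinitely many members of the sequence in which $|B|\le n^{2-\varepsilon}$ and every witnessing triple has a member in $B$. Declare the walks outside $B$ good. ∎

## 5. The lower bounds

Let $B$ be a bipartite graph with parts $X,Y$. Form $B[h]$ by replacing each $x\in X$ with a clique of size $h$, completely joined to $N_B(x)$. For every $r\ge2$, the graph $B[h]$ contains at least $\binom h{r-1}e(B)$ copies of $K_r$.

Put $U_u=\{u\}$ for $u\in X$, and $U_u=N_B(u)$ for $u\in Y$. Consider vertices $u,v$ of $B$ that are distinct, or equal and in $X$. Let $\epsilon\in\{0,1,2\}$ be the number of them in $Y$.

- If $u\ne v$, a *link* is a path from $U_u$ to $U_v$, of positive length at most $\ell-\epsilon$, that avoids $\{u,v\}\cap Y$.
- If $u=v$, a *link* is a cycle through $u$ of length at most $\ell$.

**Lemma 15.** *Suppose that for all such $u,v$ we have $|U_u\cap U_v|\le a$, and every family of links that are pairwise disjoint in $Y$ has size at most $ah$. Then $B[h]$ is $\Theta_{\ell,t}$-free for $t>a\ell h$.*

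*Proof.* Fix two vertices of $B[h]$, lying over $u$ and $v$. Let $T$ consist of the vertices over $U_u\cap U_v$, together with the $Y$-vertices of a maximal family of links that are pairwise disjoint in $Y$. Then $|T|\le ah+ah\ell/2\le a\ell h$. It suffices to show that every path $P$ of length $\ell$ between our two vertices has an interior vertex in $T$.

Remove those ends of $P$ that lie in $Y$, and project to $B$, contracting steps inside cliques. This gives a walk of length at most $\ell-\epsilon$ from some $x\in U_u$ to some $x'\in U_v$. If $x\ne x'$, this walk contains a link.

If $x=x'$ and an interior vertex of $P$ lies over $x$, we are done. If $x=x'$ and there is no such vertex, then $u=v=x$. Since $\ell\ge3$, the walk leaves $x$ and returns to it through different vertices of $Y$. So it again contains a link.

By maximality, the link has a $Y$-vertex in $T$. That vertex is interior to $P$. ∎

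**The range $t\ge\log n$.** Take $A$ large, so that $n\ge t^A$ is large too. Put
$$N=\lfloor n/2\rfloor,\qquad h=\lfloor t/(21\ell)\rfloor,\qquad\Lambda=\gamma h^\beta N^{1/\ell},$$
where $\gamma=\gamma(\ell)>0$ is small. Let $|X|=\lfloor N/h\rfloor$ and $|Y|=N$, and include each edge independently with probability $\Lambda/N$.

For large $A$ we have $\Lambda/h\ge n^{1/(2\ell)}$ and $\Lambda^2/N\le n^{-1/4}$. By Chernoff's inequality and union bounds, with probability $1-o(1)$:

- $e(B)\ge\Lambda N/(4h)$;
- every vertex of $Y$ has degree at most $2\Lambda/h$;
- any two vertices of $Y$ have at most $20$ common neighbours.

Fix $u,v$, and condition on the edges at $\{u,v\}\cap Y$, subject to this degree bound. Put $J=2j+\epsilon\le\ell$. The expected number of links of length $2j$ is at most
$$\Big(\frac{2\Lambda}h\Big)^{\epsilon}N^j\Big(\frac Nh\Big)^{j-1}\Big(\frac\Lambda N\Big)^{2j}\le\frac{4h\Lambda^J}{Nh^{\lceil J/2\rceil}}\le\frac{4h\Lambda^\ell}{Nh^{\lceil\ell/2\rceil}}=4\gamma^\ell h.$$
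The second inequality uses $\Lambda\ge h$. So the expected total number of links is at most $2\ell\gamma^\ell h$.

Links that are disjoint in $Y$ are edge-disjoint, and hence occur independently. As in [7], the probability that $h$ such links exist is at most
$$\frac{(2\ell\gamma^\ell h)^h}{h!}\le(6\ell\gamma^\ell)^h\le n^{-3}.$$
The last inequality holds for small $\gamma$, because $h\ge(\log n)/(42\ell)$.

A union bound over $u,v$ gives a graph $B$ satisfying the hypotheses of Lemma 15 with $a=20$. So $B[h]$ is $\Theta_{\ell,t}$-free and has at most $n$ vertices. Its number of copies of $K_r$ is
$$\Omega_r(h^{r-2}\Lambda N)=\Omega_{\ell,r}(t^{r-2+\beta}n^{1+1/\ell}).$$
Taking $r=2$ completes Theorem 3. For $r\ge3$, (5) gives the lower bound in Theorem 4.

**The case $\ell=3$, $t\ge6r$.** Put $h=\lfloor(t-1)/6\rfloor\ge r-1$. Choose a prime $q$ with $n/16\le hq^3\le n/2$. For $n\ge t^4$ we have $q\ge h$. Fix $I\subseteq\mathbb F_q$ of size $h$.

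Let $X=\mathbb F_q^3$. Let $Y$ be the set of affine lines with a direction $(1,z,z^2+i)$, where $z\in\mathbb F_q$ and $i\in I$. Let $B$ be the incidence graph. Then $|Y|=hq^3$ and $e(B)=hq^4$.

Two lines share at most one point, and two points lie on at most one line. A plane contains at most $2h$ of the chosen directions, since for each $i$ the value $z$ must be a root of a nonzero polynomial of degree at most two.

An incident point and line have no links. For a nonincident point and line, every link uses a line through the point in the plane that they span, so there are at most $2h$ links. Lemma 15 therefore applies with $a=2$.

Thus $B[h]$ is $\Theta_{3,t}$-free, has at most $n$ vertices, and contains at least
$$\binom h{r-1}hq^4=\Omega_r(t^{r-4/3}n^{4/3})$$
copies of $K_r$. By (5), this completes the proof of Theorem 4. ∎
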